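\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\Est}{E_{\mathrm{st}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
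\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}

\title[Mirror symmetry for finite group actions]{Mirror symmetry for finite group actions on Higgs bundle moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the fixed points of finite group actions on moduli spaces of Higgs bundles for Langlands dual semisimple groups. The actions may combine automorphisms of the curve, outer automorphisms of the group, scaling of the Higgs field and tensorization. We prove that twisted equivariant Higgs bundles with regular local types have dual Hitchin systems and satisfy topological mirror symmetry, for arbitrary ramified twisting by outer automorphisms. We then match the stringy cohomology of the fixed loci of all automorphisms of finite order, and attach to every finite group of symmetries a mirror group. The main ingredients are the principal gradings of twisted loop algebras and the non-archimedean integration method of Groechenig--Wyss--Ziegler.
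\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of the problem}
Let $X$ be a compact Riemann surface and $G$ a simply connected semisimple complex Lie group with centre $Z$. The group
\begin{equation*}
H^1(X,Z)\rtimes(\Aut(X)\times\Out(G))\times\C^* \tag{$\star$}
\end{equation*}
acts on the moduli space $M(X,G)$ of $G$-Higgs bundles. Barajas, Basu and Garc\'ia-Prada \cite{BBG} describe the fixed points of its finite subgroups by means of twisted equivariant Higgs bundles. One of their motivations is the mirror symmetry between Higgs bundles for $G$ and for its Langlands dual \cite{HT,KW}. They also point to the cohomology and the Hitchin fibres of the fixed loci as objects of further study. This paper addresses the resulting question: \emph{how are the fixed loci for $G$ related to those for the dual group?}

Without a group action, duality of the generic Hitchin fibres is due to Hausel--Thaddeus \cite{HT} in type A and to Donagi--Pantev \cite{DP} in general; see also \cite{CZ}. The equality of stringy Hodge numbers conjectured in \cite{HT} for $\SL(n,\C)$ and $\mathrm{PGL}(n,\C)$ was proved by Groechenig--Wyss--Ziegler \cite{GWZ1} and again by Maulik--Shen \cite{MS}. Parabolic versions for classical groups appear in \cite{GO,Sh,WWW}, and a conjecture for all groups, in terms of BPS cohomology, in \cite{BDIKP}. Unramified quasi-split groups are treated in \cite{GWZ2}, over the anisotropic part of the Hitchin base. The fixed loci of \cite{BBG} bring in two further features. The structure group can be twisted by outer automorphisms along a \emph{ramified} cover, and the automorphisms can move the Hitchin base and rescale the symplectic form. We deal with both, for all $G$ and over the whole base.

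We write $\check G$ for the simply connected group with root system dual to that of $G$, and $\check Z$ for its centre. The Langlands dual of $G$ is $\check G/\check Z$, and $\Out(\check G)=\Out(G)$.

\subsection{Twisted equivariant Higgs bundles}
Let $\Lambda$ be a finite group acting faithfully on $X$, with any homomorphism $\Lambda\to\Out(G)$. Let $g$ be the genus of $C=X/\Lambda$ and $\ell$ the number of branch points. We assume throughout that $2g+\ell\geq4$.

A local type at an isotropy point is \emph{regular} if the subalgebra of $\fg$ that it fixes is abelian. For a collection $\lambda$ of regular local types, Section \ref{s:higgs} defines a moduli space $M$ of twisted $\Lambda$-equivariant $G$-Higgs bundles. If $\ell>0$ and $\lambda$ is generic, $M$ is the coarse space of a smooth orbifold $\cM$. If $\Lambda$ is trivial, $M=M(X,G)$. A finite abelian group $K$, equal to $H^1(X,Z)$ when $\Lambda$ is trivial, acts on $M$ by tensorization.

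Any collection $\check\lambda$ of regular local types for $\check G$ gives $\check M$ and $\check K$ in the same way. Poincar\'e duality is a perfect pairing $\langle\ ,\ \rangle:K\times\check K\to\C^*$. The quotient $\check M/\check K$ parametrizes Higgs bundles for the Langlands dual group. The stringy $E$-function $\Est$ is recalled in Section \ref{s:stringy}.

\medskip
\noindent{\bf Theorem A} (Theorem \ref{t:dual} and Corollary \ref{c:groups}). {\it The spaces $M$ and $\check M/\check K$ fibre over the same Hitchin base, their generic fibres are dual abelian varieties, and}
$$\Est(M)=\Est(\check M/\check K).$$

\subsection{Fixed points of one automorphism}
Let $\Sigma$ be the subgroup of $\Aut(X)\times\Out(G)\times\C^*$ which normalizes $\Lambda$ and preserves $\lambda$ and $\check\lambda$. Then $K\rtimes\Sigma$ acts on $M$ and $\check K\rtimes\Sigma$ acts on $\check M$. For trivial $\Lambda$ these are the groups $(\star)$.

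Let $\gamma\in\Sigma$ have finite order and let $\alpha\in K$. The group $K^\gamma$ acts on the fixed locus of $\alpha\gamma$, and each $\check\alpha\in\check K$ is a character of $K^\gamma$. We denote by $E(M;\alpha\gamma)_{\check\alpha}$ the corresponding isotypic part of the stringy $E$-function of this fixed locus.

\medskip
\noindent{\bf Theorem B} (Corollary \ref{c:one}). {\it For every $\gamma\in\Sigma$ of finite order, $\alpha\in K$ and $\check\alpha\in\check K$,
$$E(M;\alpha\gamma)_{\check\alpha}=E(\check M;\check\alpha\gamma)_{\alpha}.$$
If $\lambda$ and $\check\lambda$ are generic, then $H^*_c(\cM^{\alpha\gamma})_{\check\alpha}$ and $H^*_c(\check\cM^{\check\alpha\gamma})_\alpha$ have the same Hodge numbers, once each component is shifted by its age.}
\medskip

Thus tensorization on one side becomes a character on the other, as in the exchange of electric and magnetic fluxes in \cite{KW}. The two fixed loci need not be symplectic, and no regularity is required of the local types of $\gamma$.

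\subsection{General finite groups}
Let $\Gamma\le K\rtimes\Sigma$ be finite, with image $\Gamma_0\le\Sigma$, and put $\Delta=\Gamma\cap K$. Then $\Gamma$ is determined by $\Delta$, $\Gamma_0$ and a $1$-cocycle $c:\Gamma_0\to K/\Delta$. We define the \emph{mirror group}
$$\check\Gamma=\Delta^\perp\rtimes\Gamma_0\le\check K\rtimes\Sigma .$$
Since $K/\Delta$ is dual to $\Delta^\perp$, cup product with $c$ gives a class $\epsilon\in H^2(\check\Gamma,\C^*)$, that is, a discrete torsion. It is trivial when $\Gamma=\Delta\rtimes\Gamma_0$. The passage from $\Delta$ to $\Delta^\perp$ is familiar from the orbifold construction of Greene--Plesser \cite{GP}.

\medskip
\noindent{\bf Theorem C} (Corollary \ref{c:groups}). {\it For every finite subgroup $\Gamma$ of $K\rtimes\Sigma$, and in particular for every finite subgroup of $(\star)$,}
$$\Est(M/\Gamma)=\Est^{\epsilon}(\check M/\check\Gamma).$$

\subsection{Outline of the paper}
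Section \ref{s:higgs} sets up the moduli spaces. Section \ref{s:dual} proves the duality of the Hitchin systems. Its key point is that, at a regular isotropy point, the monodromy of the cameral cover fixes only central elements of the maximal torus. Section \ref{s:stringy} expresses stringy invariants as volumes over local fields. Section \ref{s:general} proves a Fourier inversion formula for commuting pairs of automorphisms, from which the three identities follow, and gives examples.

The comparison of volumes fibre by fibre through Tate duality is the method of \cite{GWZ1,GWZ2}. For trivial $\Lambda$, Theorem A is a direct combination of that method with \cite{DP}. To reach the fixed loci we apply it to tamely ramified twists of the whole Hitchin system, base included.

\subsection{Further developments}
Three limits of our results suggest further work. Theorem A concerns regular local types only, since Lemma \ref{l:local} uses regularity in an essential way. We treat the topological type containing the Hitchin section, so the gerbes of \cite{HT} do not appear. Finally, our identities are numerical, and we do not construct an equivalence of categories inducing them.

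\section{Twisted equivariant Higgs bundles}\label{s:higgs}

\subsection{Notation}
Fix a pinning of $G$, with maximal torus $T$ and Weyl group $W$, and let $\Out(G)$ act by pinned automorphisms. Let $Q\subset P$ be the root and weight lattices, and $Q^\vee\subset P^\vee$ the coroot and coweight lattices. Let $(e,2\rho^\vee,f)$ be the principal $\mathfrak{sl}_2$-triple of the pinning. By \cite{Ko}, the slice $e+\fg^f$ consists of regular elements and maps isomorphically to $\fc=\ft/W$. Moreover, the negative unipotent subgroup $N^-$ acts freely on $e+\mathfrak b^-$.

The Killing form identifies $\ft$ with $\ft^*$, and hence $\fc$ with its analogue for $\check G$. We give $\check\fg$ the corresponding invariant form.

Let $\pi:X\to C$ be the quotient map, $D\subset X$ the set of isotropy points and $D_C=\pi(D)$. The line bundle $L=K_X(D)=\pi^*K_C(D_C)$ has positive degree.

\subsection{Regular local types}\label{s:types}
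Let $x\in D$ have isotropy group $\Lambda_x$ of order $m=m_x$, with a generator acting on $G$ by $\theta=\theta_x$. Choose a coordinate $z$ in which $\Lambda_x$ acts linearly, and put $t=z^m$. The invariant $\fg$-valued Laurent series form a twisted loop algebra. It is topologically spanned by spaces $\fg_kt^k$, where $k\in\frac1m\Z$ and $\fg_k$ is an eigenspace of $\theta$. Put
$$\fii^+=\mathfrak n^\theta\oplus\prod_{k>0}\fg_kt^k,\qquad \fii=\ft^\theta\oplus\fii^+,$$
where $\mathfrak n$ is the positive nilpotent subalgebra. The \emph{fundamental alcove} is the set of points of $\ft^\theta_\R$ at which all the affine roots occurring in $\fii^+$ are positive.

\begin{definition}
A collection of \textbf{regular local types} is a $\Lambda$-equivariant choice of coweights $\lambda_x\in(P^\vee)^{\theta_x}$, for $x\in D$, with $\lambda_x/m_x$ in the fundamental alcove.
\end{definition}

By the classification of automorphisms of finite order \cite[Ch.~8]{Kac}, every local type with abelian fixed subalgebra arises in this way, up to conjugation. Consider the $\Lambda$-equivariant $T/Z$-bundles
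$$E_1=\rho^\vee(L^{-1}),\qquad E_\lambda=E_1\otimes\mathcal O\Big(\sum_{x\in D}\lambda_x\,x\Big).$$
Let $\cG=E_\lambda\times^{T/Z}G$. This is a group scheme over $X$ with an action of $\Lambda$.

\begin{definition}
A \textbf{twisted equivariant Higgs bundle of type $\lambda$} is a pair $(E,\varphi)$. Here $E$ is a $\Lambda$-equivariant $\cG$-torsor which is equivariantly trivial locally over $C$, and $\varphi\in H^0(X,\ad E\otimes K_X)^\Lambda$.
\end{definition}

If $E_\lambda$ lifts to a twisted equivariant $G$-bundle, these are the objects of \cite[Section 4]{BBG} with the cocycle and local types of the lift. Using $\cG$ avoids the choice of a lift, and in particular of a theta characteristic.

Trivialize $L$ near $x$ by $dt/t$. Invariant sections of $\ad E_\lambda$ are then the elements of $\fii$, and Higgs fields are the elements of $\fii^+dt/t$. The fixed subgroup of an automorphism of $G$ of finite order is connected \cite{St}. So the invariant sections of $\cG$ form the Iwahori group $I=T^\theta\exp\fii^+$. It follows that the stack of all twisted equivariant Higgs bundles does not depend on $\lambda$. Nor does it change if $X$ is replaced by a larger Galois cover of $C$ branched over $D_C$. Only the stability condition changes.

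\subsection{The moduli space and the Hitchin section}
Stability is tested on $\Lambda$-invariant parabolic reductions preserved by $\varphi$. We call $\lambda$ \textbf{generic} if every semistable object is stable.

Let $\fc_L$ be the twist of $\fc$ by $L$. The slice $e+\fg^f$ makes it a vector bundle, a sum of powers $L^d$ with $d\geq2$. The Hitchin map $h$ takes values in
$$B=H^0(X,\fc_L(-D))^\Lambda .$$
This is the variety of invariant sections of $\fc_L$ sending $D$ to the origin, so it is the same for $G$ and $\check G$.

For $a\in B$, the element $\varphi_a=e+a$ is an invariant section of $\ad E_1\otimes L$, and it lies in $\fii^+dt/t$ at each $x\in D$. It is therefore a Higgs field on the trivial $\cG$-torsor, with $h(\varphi_a)=a$. This is the \textbf{Hitchin section}.

\begin{lemma}\label{l:moduli}
The semistable objects have a quasi-projective moduli space, proper over $B$. If $\lambda$ is generic, they form a smooth symplectic Deligne--Mumford stack. If $D\ne\emptyset$, generic types exist after enlarging the cover.
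\end{lemma}

\begin{proof}
First forget $\Lambda$. A $\cG$-Higgs bundle is a $G/Z$-Higgs bundle of a fixed topological type together with one of finitely many lifts. So the semistable ones have a quasi-projective moduli space with proper Hitchin map \cite{Fa,Si}. Equivariant semistability agrees with semistability \cite[Section 5.1]{BBG}.

By \cite{AHR}, the quotient of the semistable stack by $\Lambda$ has the form $[U/H]$, \'etale locally on its moduli space. Here $U$ is affine and $H$ is reductive, with a homomorphism to $\Lambda$ whose kernel we call $H_0$. The equivariant objects form the union of the stacks $[U^s/Z_{H_0}(s)]$, over the finitely many conjugacy classes of sections $s:\Lambda\to H$. The maps $U^s/\!\!/Z_{H_0}(s)\to U/\!\!/H$ are finite \cite{Lu}, and local types are locally constant. This proves the first assertion.

A stable object has no infinitesimal automorphisms. Its deformation complex is self-dual, so it is unobstructed and its tangent space is symplectic. This gives the second assertion.

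Finally, take an invariant reduction to a proper parabolic subgroup, and let $\chi$ be the sum of the roots of the nilradical of its standard conjugate. The degree of the associated equivariant line bundle is determined modulo $|\Lambda|$ by its isotropy weights. After division by $|\Lambda|$ it is therefore congruent to
$$\sum_{x\in D/\Lambda}\chi(w_x\lambda_x/m_x)\quad\text{modulo }\ |\Out(G)|^{-1}\Z,$$
for some $w_x\in W^{\theta_x}$. It cannot vanish if $(\lambda_x/m_x)$ avoids finitely many hyperplanes. We can arrange this once the $m_x$ are large, and they can be made large because $\pi_1(C\setminus D_C)$ is residually finite.
\end{proof}

We shall see that the general fibre of $h$ is irreducible. Let $M$ be the irreducible component of the moduli space which dominates $B$. For trivial $\Lambda$, a theta characteristic lifts $E_1$ to $G$ and identifies $M$ with $M(X,G)$. For generic $\lambda$, $M$ is the whole moduli space (Remark \ref{r:connected}).

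\subsection{Group actions}
Let $\cZ=(\pi_*Z)^\Lambda$ and $K=H^1(C,\cZ)$. The sheaf $\cZ$ is central in $(\pi_*\cG)^\Lambda$, so $K$ acts on $M$ by tensorization. The groups $Z\cong P^\vee/Q^\vee$ and $\check Z\cong P/Q$ are dual, and cup product gives the perfect pairing between $K$ and $\check K$.

The group $\Sigma$ of the introduction acts on $\cG$ and on Higgs fields. It therefore acts on $M$ and $B$, and it preserves the Hitchin section. For trivial $\Lambda$, this action of $\Aut(X)$ differs from pullback of $G$-bundles by a cocycle with values in $H^1(X,Z)$, which records the change of theta characteristic. Hence $K\rtimes\Sigma$ is the group $(\star)$.

\section{Duality of the Hitchin systems}\label{s:dual}

\subsection{Local structure at isotropy points}
We use the principal grading, in the spirit of \cite{Vi,RLYG}. Fix $x\in D$. The discussion splits over the $\theta$-orbits of simple factors of $G$, so suppose there is only one.

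The algebra $\fii^+$ is topologically generated by the simple affine root vectors $e_0t^{k_0},e_1,\dots,e_r$; see \cite[Ch.~8]{Kac}. Here $e_1+\dots+e_r=e$, and $e_0$ is a lowest weight vector for $\fg^\theta$, so that $e_0\in\fg^f$. The weights $\beta_0,\dots,\beta_r$ of $T^\theta$ on these vectors satisfy a single linear relation, and its coefficients are positive.

Define the integer $\nu$ by $k_0\nu+\beta_0(\rho^\vee)=1$, and put $u=t^{1/\nu}$. Conjugation by $\rho^\vee(u)$ identifies $\fii$ with $\prod_{k\ge0}\fg[k]u^k$. Here $\fg=\bigoplus_{k\in\Z/\nu}\fg[k]$ is the grading defined by an automorphism $\vartheta$, and
$$\fg[0]=\ft^\theta,\qquad \fg[1]=\C e_0\oplus\dots\oplus\C e_r,\qquad G^\vartheta=T^\theta .$$
The group $I$ becomes the group of $\mu_\nu$-equivariant maps from the $u$-disc to $G$. A Higgs field becomes $u\psi(u)\,dt/t$, with $\psi(0)\in\fg[1]$.

For $\varphi_a$ we have $\psi(0)=e+ce_0$, where $c$ is the coefficient of $e_0t^{k_0}$ in $a$. We say that $a$ is \textbf{non-degenerate} at $x$ if $c\neq0$, for each orbit of simple factors.

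\begin{lemma}\label{l:local}
Let $a$ be non-degenerate at $x$. Then all local Higgs fields with invariants $a$ are conjugate under $I$, and for each of them $\psi(0)$ is regular semisimple. The fixed subgroup of $\vartheta$ in the maximal torus centralizing $\psi(0)$ is $Z^\theta$.
\end{lemma}

\begin{proof}
If an element of $\fg[1]$ has a vanishing coordinate, then $0$ lies in the closure of its $T^\theta$-orbit, so it is nilpotent. Otherwise its orbit is closed, so it is semisimple \cite{Vi}. In that case it is also $T^\theta$-conjugate to some $e+c'e_0$. This element lies in Kostant's slice. It is therefore regular, and $c'$ is determined by its image in $\fc$.

The image of $\psi(0)$ in $\fc$ depends only on $a$. Hence, if $\psi$ and $\psi'$ come from two Higgs fields with invariants $a$, then $\psi(0)$ and $\psi'(0)$ are regular semisimple and $T^\theta$-conjugate. The elements of $G$ conjugating $\psi(u)$ to $\psi'(u)$ form a smooth family over the disc. This family has a $\mu_\nu$-action with a fixed point over $u=0$, and linearizing the action there gives an equivariant section. This section is the required element of $I$.

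Finally, an element of $G^\vartheta=T^\theta$ fixing $e+ce_0$ is killed by every simple root, so it is central.
\end{proof}

\subsection{The generic fibre}

\begin{lemma}\label{l:open}
There is a dense $\Sigma$-invariant open set $B^\circ\subset B$ whose elements are non-degenerate at each point of $D$, for both $G$ and $\check G$, and transverse to the discriminant elsewhere. The stable locus has dimension $2n$, where $n=\dim B$.
\end{lemma}

\begin{proof}
We have $B=H^0(C,V)$, where $V=(\pi_*\fc_L(-D))^\Lambda$. This bundle is a sum of bundles $K_C(D_C)^d\otimes V_d$, with $d\ge2$ and $V_d=(\pi_*\mathcal O(-D)\otimes R_d)^\Lambda$ for a representation $R_d$ of $\Lambda$.

The bundle $\pi^*(V_d(D_C))$ contains $\mathcal O\otimes R_d$ as a subsheaf of full rank, so its quotients have non-negative degree. Every quotient of $V$ therefore has slope at least $2(2g-2+\ell)-\ell\geq2g$. Hence $V$ is globally generated and $H^1(C,V)=0$. Transversality follows from Bertini's theorem. Non-degeneracy follows because $c$ is a non-zero linear form on a fibre of $V$.

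Since $\fg^f\cong\ft$ as representations of $\Out(G)$, Riemann--Roch gives
$$2\dim B=(2g-2)\dim G+\sum_{x\in D/\Lambda}(\dim G-\dim T^{\theta_x})=-2\chi\big(C,(\pi_*\ad E)^\Lambda\big).$$
The last number is the dimension of the stable locus.
\end{proof}

Fix $a\in B^\circ$ and work in the analytic topology. Let $\widetilde C$ be the normalization of the cameral cover of $X$ defined by $a$. The group $\widetilde W=W\rtimes\Lambda$ acts on it, with quotient map $p:\widetilde C\to C$. Let $j:U\to C$ be the complement of the branch points. The lattices $Q^\vee\subset P^\vee$ define local systems $\LL\subset\LL'$ on $U$. Let $\underline T$ be the sheaf of holomorphic maps to $T$, and set
$$J=(p_*\underline T)^{\widetilde W},\qquad \Lie J=(p_*\mathcal O\otimes\ft)^{\widetilde W},\qquad J'=\Lie J/j_*\LL' .$$
Thus $J'$ is the fibrewise identity component of the analogue of $J$ for $T/Z$.

\begin{proposition}\label{p:fibre}
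Let $a\in B^\circ$.
\begin{enumerate}
\item Twisted equivariant Higgs bundles with invariants $a$ are equivalent to $J$-torsors on $C$, and $\varphi_a$ corresponds to the trivial torsor.
\item There is an exact sequence $1\to\cZ\to J\to J'\to1$.
\item $H^0(C,J')=0$, and every object with invariants $a$ is stable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Away from $D$, transversality forces the Higgs field to be regular. Indeed, the discriminant has zero differential at the non-regular elements lying over its smooth locus. So the object is locally isomorphic to $\varphi_a$, and its automorphisms form the regular centralizer.

By \cite{DG} and \cite[Section 2.4]{Ngo}, the regular centralizer consists of the equivariant maps from the cameral cover to $T$ which take values in $\ker\beta$ at the points fixed by a reflection $s_\beta$. As $G$ is simply connected, $T^{s_\beta}=\ker\beta$, so this sheaf is $J$.

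At a point of $D$, Lemma \ref{l:local} gives the local isomorphism with $\varphi_a$. It also shows that the centralizer of $\psi$ is a torus over the $u$-disc. The equivariant sections of this torus are exactly the sections of $J$.

(2) The local monodromy $w$ at a branch point has $T^w=\ker\beta$ away from $D$, and $T^w=Z^\theta$ at $D$, by Lemma \ref{l:local}. In both cases the image of $T^w$ in $T/Z$ is connected. In the first case this holds because $\beta$ is primitive in $Q$. So $J$ maps to $J'$. The exponential map shows that it is onto, and the kernel is $\cZ$.

(3) By (2), a section of $J'$ is an automorphism of the $G/Z$-bundle induced by $E_1$ which fixes $\varphi_a$. Since $\deg L>0$, it preserves the Harder--Narasimhan reduction, which is the reduction to the negative Borel subgroup. Its component in $T/Z$ fixes $e$, so it is trivial. Its component in $N^-$ is then trivial as well, because $N^-$ acts freely on $e+\mathfrak b^-$.

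In particular $\LL_\R$ has no non-zero global section. An invariant reduction to a proper parabolic subgroup, preserved by the Higgs field, would give one: the sum of the coroots of the nilradical. So there is no such reduction.
\end{proof}

Write $A_a=H^1(C,J)$ for the fibre of $M$ over $a$. Let $A'_a$ be the identity component of $H^1(C,J')$. We use the same notation, with a check, for $\check G$.

\subsection{The duality theorem}

\begin{theorem}\label{t:dual}
Over $B^\circ$, the spaces $M$ and $\check M$ are abelian schemes $A$ and $\check A$, with the Hitchin sections as origins. The groups $K$ and $\check K$ act freely by translations. The isogenies
$$A\to A'=A/K\qquad\text{and}\qquad\check A\to\check A'=\check A/\check K$$
are dual to each other, compatibly with $\Sigma$. The Weil pairing between their kernels is the cup product, up to sign.
\end{theorem}

\begin{proof}
The maps $H^i(C,j_*\LL_\R)\to H^i(C,\Lie J)$ are isomorphisms. For $i=1$ this is the $\widetilde W$-invariant part of the Hodge decomposition on $\widetilde C$. For $i=0,2$ both sides vanish, since $\LL_\R$ has no global sections. Call the first cohomology group $V_a$. The exact sequence
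$$0\to j_*(\LL_\R/\LL)\to J\to\Lie J/j_*\LL_\R\to0$$
then gives $A_a=H^1(C,j_*(\LL_\R/\LL))$.

For any local system $\mathbb E$ on $U$, the group $H^1(C,j_*\mathbb E)$ is the image of $H^1_c(U,\mathbb E)$ in $H^1(U,\mathbb E)$. By Poincar\'e duality, the Pontryagin dual of $A_a$ is therefore $H^1(C,j_*\LL^*)$.

The lattice dual to $Q^\vee$ is $P$, which is the coweight lattice of $\check G$. Thus $\LL^*=\check\LL'$. The definition of $\check J'$, together with $H^0(C,\check J')=0$, gives an exact sequence
$$0\to H^1(C,j_*\LL^*)\to\check V_a\to\check A'_a\to0 .$$
So the Pontryagin dual of $A_a$ is the lattice $H_1(\check A'_a,\Z)$. This shows that $A_a$ is connected, and that cup product $V_a\times\check V_a\to\R$ makes $H_1(A_a,\Z)$ and $H_1(\check A'_a,\Z)$ dual lattices.

Cup product respects the Hodge structures, which are polarized by $\widetilde C$ and the Killing form. Hence $A_a$ and $\check A_a'$ are dual abelian varieties. By symmetry, so are $A'_a$ and $\check A_a$.

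Parts (2) and (3) of Proposition \ref{p:fibre} show that $A_a\to A_a'$ is an isogeny with kernel $K$. This isogeny and its counterpart induce the identity on $V_a$ and $\check V_a$, so they are dual. The Weil pairing evaluates a character in $H^1(C,j_*\LL^*)$ on $K\subset A_a$. This is the cup product with its reduction in $\check K$.

All these constructions are natural in $a$ and under $\Sigma$. An isomorphism of the variations of Hodge structure of two abelian schemes is algebraic \cite[4.4.3]{De}, so the duality holds over $B^\circ$.
\end{proof}

\begin{remark}\label{r:connected}
Let $\lambda$ be generic. The symplectic form has weight one under $\C^*$, so the proper fibre $h^{-1}(0)$ is isotropic. All fibres then have dimension at most $n$, and every component of the moduli space dominates $B$. Hence there is only one component. The general object has automorphism group $H^0(C,J)=Z^\Lambda$. Removing this group from all stabilizers gives the orbifold $\cM$ of the introduction.
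\end{remark}

\subsection{The volume form}
Let $\omega=d\sigma$ be the symplectic form, where $\sigma$ is the Liouville form, and put $\Omega=\omega^n$. An element of $K\rtimes\Sigma$ with component $\mu\in\C^*$ multiplies $\Omega$ by $\mu^n$.

A multiple of the Killing form maps $P^\vee$ into $Q$. It induces a $\Sigma$-equivariant isogeny $\kappa:A'\to\check A$, equal to its own dual up to sign.

\begin{lemma}\label{l:form}
The pullback of $\check\Omega$ under $A\to A'\xrightarrow{\kappa}\check A$ is a non-zero constant multiple of $\Omega$. Moreover, $\Omega$ extends to a regular form on every resolution of $M$.
\end{lemma}

\begin{proof}
Let $\xi_a$ be the tautological $\ft$-valued $1$-form on $\widetilde C$. The restriction of $\sigma$ to $A_a$ is the invariant form given by Serre pairing with $\xi_a$ on $H^1(\widetilde C,\mathcal O\otimes\ft)^{\widetilde W}$. In particular the fibres are Lagrangian. So $\Omega$ depends only on the contractions of $\omega$ with vertical vectors.

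The vertical space is spanned by $H_1(A_a,\Z)$. The contraction of $\omega$ with a locally constant cycle $y$ is $\pm d\oint_y\sigma$. The Killing form identifies $\xi_a$ with $\check\xi_a$, so the periods of $\sigma$ and of the pullback of $\check\sigma$ differ by a constant factor. This proves the first claim.

Regularity of a form can be tested on any smooth birational model which is proper over $B$. If $D\neq\emptyset$, we may therefore take $\lambda$ generic, by Section \ref{s:types} and Lemma \ref{l:moduli}. Then $M$ has quotient singularities, and $\Omega$ extends.

If $D=\emptyset$, the forgetful map sends $A$ into the smooth locus of $M(X,G)$, by Theorem \ref{t:dual} for trivial $\Lambda$. The variety $M(X,G)$ has rational singularities, by \cite{HSS} and Simpson's isosingularity theorem \cite{Si}. So its symplectic form is regular on a resolution \cite{KS}. Up to a constant, $\omega$ is the pullback of that form, and it is therefore regular on a resolution of $M$.
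\end{proof}

\section{Stringy invariants of fixed loci}\label{s:stringy}

\subsection{Definitions}
For an automorphism $g_2$ of finite order of a variety $S$, put
$$E(S\,|\,g_2)=\sum_{i,p,q}(-1)^i\operatorname{tr}\big(g_2^*\ \text{on}\ \mathrm{Gr}_F^p\mathrm{Gr}^W_{p+q}H^i_c(S,\C)\big)u^pv^q .$$

Let $\Gamma\le K\rtimes\Sigma$ be finite. Choose an equivariant resolution $Y\to M$, an isomorphism over $B^\circ$, such that $\operatorname{div}\Omega=\sum b_jD_j$. We require the $D_j$ to be smooth and $\Gamma$-invariant, possibly disconnected, with normal crossings. By Lemma \ref{l:form}, $b_j\geq0$.

At a fixed point of $g_1\in\Gamma$, take coordinates in which $g_1$ is diagonal and the $D_j$ through the point are coordinate hyperplanes. Write the eigenvalues as $\exp(2\pi i r_k)$ with $0\le r_k<1$. Put
$$s=\sum_kr_k(b_k+1),$$
where $b_k$ is the order of $\Omega$ along the $k$-th coordinate hyperplane. For a set $\mathbf j$ of indices, let $Y^{g_1}_{\mathbf j,s}$ be the set of fixed points with this value of $s$ which lie on exactly the $D_j$ with $j\in\mathbf j$.

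Following Batyrev \cite{Ba}, for commuting $g_1,g_2\in\Gamma$ we define
\begin{equation}\label{e:def}
E(M;g_1,g_2)=\sum_{\mathbf j,s}(uv)^sE(Y^{g_1}_{\mathbf j,s}\,|\,g_2)\prod_{j\in\mathbf j}\frac{uv-1}{(uv)^{b_j+1}-1}.
\end{equation}
For $\epsilon\in H^2(\Gamma,\C^*)$, let $\epsilon(g_1,g_2)$ be its pullback to $H^2(\Z^2,\C^*)=\C^*$, and set
$$\Est^\epsilon(M/\Gamma)=\frac1{|\Gamma|}\sum_{g_1g_2=g_2g_1}\epsilon(g_1,g_2)E(M;g_1,g_2).$$
We omit $\epsilon$ when it is trivial. For trivial $\Lambda$ or generic $\lambda$, the form $\Omega$ generates the canonical sheaf of $M$. Then $\Est(M/\Gamma)$ is the stringy $E$-function of the quotient with its branch divisor \cite{Ba}.

\subsection{Volumes}
Let $N$ be a multiple of $|\Gamma|$. Spread out all the data over a finitely generated ring $R\subset\C$ containing $1/N$ and $\zeta=\exp(2\pi i/N)$, and localize $R$ as needed. For a homomorphism $R\to\F_q$, put
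$$F=\F_q(\!(\varpi)\!),\qquad F_N=\F_{q^N}(\!(\varpi^{1/N})\!),\qquad|\varpi|=q^{-1}.$$
The Galois group of $F_N/F$ is $(\Z/N)^2$. It is generated by $\tau_1:\varpi^{1/N}\mapsto\zeta^{-1}\varpi^{1/N}$ and by the inverse $\tau_2$ of the Frobenius on coefficients. The set
$$\{y\in Y(\mathcal O_{F_N}):\ \tau_1y=g_1y,\ \tau_2y=g_2y\}$$
is a compact open set of $F$-points of a twisted form of $Y$. Since $\Omega$ is invariant up to roots of unity, $|\Omega|$ is a measure on it. Let $v(g_1,g_2)$ be its volume.

The next lemma is a form of the McKay correspondence \cite{Ba,DL,GWZ1}.

\begin{lemma}\label{l:volume}
The number $q^{2n}v(g_1,g_2)$ is obtained from \eqref{e:def} by replacing $uv$ with $q$, and $E(S\,|\,g_2)$ with the number of fixed points of $\mathrm{Fr}_q\circ g_2$ on $S$.
\end{lemma}

\begin{proof}
A point of the set above reduces to an $\F_q$-point of the twist of $Y^{g_1}$ by $g_2$. Choose coordinates $y_k$ there as before, defined over $\F_q$. The points with this reduction are those with $y_k\in\varpi^{1-r_k}\mathcal O_F$, and $|\Omega|=\prod|y_k|^{b_k}|dy_k|$. It remains to note that
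$$\int_{\varpi^{1-r}\mathcal O_F}|y|^b|dy|=q^{-1}q^{r(b+1)}\frac{q-1}{q^{b+1}-1}.\qedhere$$
\end{proof}

We also use the following standard principle; see Katz's appendix to \cite{HRV} and \cite[Section 2]{GWZ1}.

\begin{lemma}\label{l:katz}
Suppose that a linear relation holds between the numbers of fixed points of $\mathrm{Fr}_q\circ g$ on finitely many varieties $S$ with automorphisms $g$ of finite order, for all homomorphisms $R\to\F_q$. Then the same relation holds between the polynomials $E(S\,|\,g)$.
\end{lemma}

Indeed, after specializing to a number field, Chebotarev's theorem turns the relation into one between the Galois representations on the eigenspaces of the automorphisms. Their Frobenius weights and Hodge--Tate weights give the Hodge numbers.

In \eqref{e:def}, $\exp(2\pi is)$ is the factor by which $g_1$ multiplies $\Omega$. Consider a linear relation between volumes in which this factor is the same for all terms. After clearing denominators and a common power of $q$, it involves only integral powers of $q$. So Lemmas \ref{l:volume} and \ref{l:katz} give the same relation between the functions \eqref{e:def}. In particular, these functions do not depend on $Y$.

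Now let $\lambda$ be generic, and let $\cM^{g_1}$ be the orbifold of pairs consisting of a point $x$ and an isomorphism $g_1x\cong x$. Let $\cM^{g_1}_s$ be the part where the age $\sum r_k$ equals $s$. The orbifold volume formula of \cite[Section 2]{GWZ2} is Lemma \ref{l:volume} with $\cM$ in place of $Y$ and all $b_k=0$. It yields
\begin{equation}\label{e:orb}
E(M;g_1,g_2)=\sum_s(uv)^sE(\cM^{g_1}_s\,|\,g_2).
\end{equation}

\section{Mirror symmetry for general $\Gamma$}\label{s:general}

\subsection{The general theorem}
Let $\gamma_1,\gamma_2\in\Sigma$ be commuting elements of finite order. They define actions of $\Z^2$ on $K$ and $\check K$. We write $H^i(K)$ for $H^i(\Z^2,K)$.

A $1$-cocycle $t=(\alpha_1,\alpha_2)$ with values in $K$ is the same thing as a commuting pair $(\alpha_1\gamma_1,\alpha_2\gamma_2)$ in $K\rtimes\Sigma$. Cohomologous cocycles give conjugate pairs. Hence
$$E(M;t)=E(M;\alpha_1\gamma_1,\alpha_2\gamma_2)$$
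depends only on the class of $t$. Cup product on the two-torus gives a perfect pairing $\langle\ ,\ \rangle:H^1(K)\times H^1(\check K)\to\C^*$.

\begin{theorem}\label{t:main}
For every $\check t\in H^1(\check K)$,
$$E(\check M;\check t)=\frac1{|H^0(K)|}\sum_{t\in H^1(K)}\langle t,\check t\,\rangle\,E(M;t).$$
The same formula holds with the roles of $G$ and $\check G$ exchanged.
\end{theorem}

\begin{proof}
All the elements $\alpha_1\gamma_1$ and $\check\alpha_1\gamma_1$ multiply the volume forms by the same factor. By Section \ref{s:stringy}, it is enough to prove the formula for the volumes $v(t)$ and $\check v(\check t)$. We include Theorem \ref{t:dual} and $\kappa$ in the data spread out over $R$. We invert the degree of $\kappa$ and the constant of Lemma \ref{l:form}, so that this constant has absolute value one in $F$.

\emph{Step 1: Galois cohomology.} Twisting by $(\gamma_1,\gamma_2)$ makes $K$ and $\check K$ into tame Galois modules over $F$, of order prime to $q$. Their cohomology is that of the tame Galois group. This group has two generators, with a single relation which says that one conjugates the other to its $q$-th power.

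We have $q\equiv1\pmod N$. In a finite group of exponent dividing $N$, the relation therefore says that the generators commute. This identifies $H^1(F,K)$ with $H^1(K)$, and likewise for $\check K$.

For both the Galois group and $\Z^2$, the cup product of $t$ and $\check t$ is the obstruction to lifting $(t,\check t)$ to one fixed finite central extension of $(K\times\check K)\rtimes\langle\gamma_1,\gamma_2\rangle$. Take $N$ divisible by the order of that extension. In both cases the obstruction is then the commutator of lifts of the generators. So the Tate pairing agrees with $\langle\ ,\ \rangle$ up to an automorphism of the roots of unity. In particular the two pairings have the same annihilators.

\emph{Step 2: integration along the fibres.} Let
$$\mathcal B=\{a\in B(\mathcal O_{F_N})\cap B^\circ(F_N):\ \tau_1a=\gamma_1a,\ \tau_2a=\gamma_2a\}.$$
Fix a translation-invariant volume form $da$ on $B$, and give the fibres of $A$ and $\check A$ the measures $|\Omega/da|$ and $|\check\Omega/da|$.

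The group $\Sigma$ preserves the origins. So for $a\in\mathcal B$, the abelian varieties $A_a,A_a',\check A_a,\check A_a'$ descend to $F$, together with their dualities and isogenies. The fibre over $a$ of the twist of $Y$ by $t$ is a torsor under $A_a$. Its class is the image of $t$ in $H^1(F,A_a)$. It therefore has a rational point exactly when $t$ lies in
$$S_a=\ker\big(H^1(F,K)\to H^1(F,A_a)\big)=\operatorname{coker}\big(A_a(F)\to A'_a(F)\big).$$

Since $Y\to B$ is proper, every point over $a$ is integral. The locus lying outside $B^\circ$ has measure zero. Thus
\begin{equation}\label{e:fubini}
v(t)=\int_{\mathcal B}\mathbf 1_{S_a}(t)\operatorname{vol}A_a(F)\,|da|,\qquad
\check v(\check t)=\int_{\mathcal B}\mathbf 1_{\check S_a}(\check t)\operatorname{vol}\check A_a(F)\,|da| .
\end{equation}

\emph{Step 3: Tate duality.} The Kummer images of dual isogenies are exact annihilators of each other \cite[I.3 and III.7]{Mi}. By Theorem \ref{t:dual}, $\check S_a=S_a^\perp$. Hence
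\begin{equation}\label{e:orth}
\sum_t\langle t,\check t\,\rangle\mathbf 1_{S_a}(t)=|S_a|\,\mathbf 1_{\check S_a}(\check t).
\end{equation}

We apply the same fact to the self-dual isogeny $\kappa$, as in \cite{GWZ1}. Its cokernel on $F$-points has order $|H^1(F,\ker\kappa)|^{1/2}$. By local duality and the local Euler characteristic formula, this equals $|(\ker\kappa)(F)|$. By Lemma \ref{l:form}, the isogenies $A_a\to A_a'\to\check A_a$ preserve the measures locally. We obtain
\begin{equation}\label{e:vol}
\operatorname{vol}\check A_a(F)=\operatorname{vol}A'_a(F)=\frac{|S_a|}{|H^0(K)|}\operatorname{vol}A_a(F).
\end{equation}

Combining \eqref{e:fubini}, \eqref{e:orth} and \eqref{e:vol} gives $\sum_t\langle t,\check t\,\rangle v(t)=|H^0(K)|\,\check v(\check t)$, as required. The argument is symmetric in $G$ and $\check G$.
\end{proof}

\begin{remark}
We may restrict the integrals to those $a$ which reduce to a given point of $B$ fixed by $\gamma_1$ and $\gamma_2$. So Theorem \ref{t:main} also holds when the strata in \eqref{e:def} are replaced by their Hitchin fibres over that point, however singular these are.
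\end{remark}

\subsection{Fixed points of one automorphism}
For $\gamma\in\Sigma$ of finite order, $\alpha\in K$ and $\check\alpha\in\check K$, put
$$E(M;\alpha\gamma)_{\check\alpha}=\frac1{|K^\gamma|}\sum_{\beta\in K^\gamma}\langle\beta,\check\alpha\rangle^{-1}E(M;\alpha\gamma,\beta),$$
and define $E(\check M;\check\alpha\gamma)_\alpha$ in the same way.

\begin{corollary}\label{c:one}
We have $E(M;\alpha\gamma)_{\check\alpha}=E(\check M;\check\alpha\gamma)_\alpha$. If $\lambda$ and $\check\lambda$ are generic, then for all $p,q\in\mathbb Q$,
$$\sum_s\dim H_c^{p-s,q-s}(\cM^{\alpha\gamma}_s)_{\check\alpha}=\sum_s\dim H_c^{p-s,q-s}(\check\cM^{\check\alpha\gamma}_s)_{\alpha}.$$
\end{corollary}

\begin{proof}
Take $(\gamma_1,\gamma_2)=(\gamma,1)$. Then $H^0(K)=K^\gamma$ and $H^1(K)=K_\gamma\times K^\gamma$, where $K_\gamma$ denotes the coinvariants. The pairing of $(\alpha,\beta)$ with $(\check\alpha,\check\beta)$ is $\langle\alpha,\check\beta\rangle\langle\beta,\check\alpha\rangle^{-1}$. So Theorem \ref{t:main} reads
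$$E(\check M;\check\alpha\gamma,\check\beta)=\sum_{\alpha\in K_\gamma}\langle\alpha,\check\beta\rangle\,E(M;\alpha\gamma)_{\check\alpha}.$$
Since $K_\gamma$ is the character group of $\check K^\gamma$, the first claim follows.

In the generic case the fixed loci are smooth orbifolds. They are proper over $B^\gamma$, equivariantly for a $\C^*$-action which contracts $B^\gamma$. Their cohomology is therefore pure. All the ages are congruent modulo $\Z$, so no cancellation occurs in \eqref{e:orb}, and the second claim follows.
\end{proof}

\subsection{The mirror of a finite group}
Let $\Gamma$, $\Gamma_0$, $\Delta$, $c$ and $\check\Gamma$ be as in the introduction. The projection $\check\Gamma\to\Delta^\perp$ is a $1$-cocycle, and $\epsilon$ is the cup product of $c$ with it.

\begin{corollary}\label{c:groups}
We have $\Est(M/\Gamma)=\Est^\epsilon(\check M/\check\Gamma)$. In particular, $\Est(M)=\Est(\check M/\check K)$.
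\end{corollary}

\begin{proof}
Fix a commuting pair $(\gamma_1,\gamma_2)$ in $\Gamma_0$, and pull $c$ back to $\Z^2$. We compare the contributions of the pairs lying over it. In $\Gamma$ these are the $K$-valued cocycles $t$ lifting $c$. In $\check\Gamma$ they are the $\Delta^\perp$-valued cocycles $y$, and $\epsilon$ weights them by $\langle c,y\rangle$.

Let $\mathcal I$ and $\mathcal N$ be the image and kernel of $H^1(\Delta^\perp)\to H^1(\check K)$. By duality, $\mathcal I$ is the annihilator of the image of $H^1(\Delta)$. Likewise, $\mathcal N$ is the annihilator of the image of $H^1(K)$ in $H^1(K/\Delta)$. If $c$ does not lift to $K$, then $\langle c,\cdot\rangle$ is non-trivial on $\mathcal N$, and both contributions vanish.

Suppose that $c$ has a lift $t_0$, so that its lifts form the coset $t_0+Z^1(\Delta)$. By Theorem \ref{t:main}, both contributions are multiples of
$$\frac1{|\Gamma_0|}\sum_{\check t\in\mathcal I}\langle t_0,\check t\,\rangle E(\check M;\check t).$$
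The coefficients are, respectively,
$$\frac{|Z^1(\Delta)|}{|\Delta|\,|H^0(\check K)|}\qquad\text{and}\qquad\frac{|\mathcal N|}{|H^0(\Delta^\perp)|}=\frac{|H^0(\check K/\Delta^\perp)|}{|H^0(\check K)|}.$$
The cochain complex $\Delta\to\Delta^2\to\Delta$ gives $|Z^1(\Delta)|=|\Delta|\,|H^2(\Delta)|$. As $H^2(\Delta)$ is dual to $H^0(\check K/\Delta^\perp)$, the coefficients agree. The last assertion is the case $\Gamma=1$.
\end{proof}

\subsection{The cases $G=\SL(n,\C)$, $\mathrm{Spin}(8,\C)$ and $E_6$}
Let the twisting be given by a connected cyclic cover $C'\to C$, ramified or not, of degree prime to $|Z|$. Then $K$ is a group of torsion points of $\mathrm{Prym}(C'/C)$, as follows.
\begin{itemize}
\item For $\SL(n,\C)$ with $n$ odd and a double cover, $K$ is the $n$-torsion. The underlying bundles are parabolic versions of the anti-invariant bundles of Zelaci \cite{Ze}.
\item For $\mathrm{Spin}(8,\C)$ twisted by triality, $K$ is the $2$-torsion.
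\item For $E_6$ and a double cover, $K$ is the $3$-torsion.
\end{itemize}
Here $\check G=G$, and we may take $\check M=M$. Suppose that $\lambda$ is generic, and apply Theorem B with $\gamma=1$ and $\alpha=1$. It shows that the part of $H^*_{c,\mathrm{orb}}(\cM)$ on which $K$ acts by a character $\check\alpha$ has the same Hodge numbers as the $K$-invariant cohomology of the fixed locus of $\check\alpha$, shifted by age. So the part of the cohomology on which $K$ acts non-trivially is computed by fixed loci of tensorization, which are the loci described by the Prym--Narasimhan--Ramanan construction of \cite{BBG}.

\subsection{The case $G=\mathrm{Sp}(2n,\C)$}
Here $\check G=\mathrm{Spin}(2n+1,\C)$. For trivial $\Lambda$, both $K$ and $\check K$ are the $2$-torsion of the Jacobian of $X$. Let $M_0(X,\mathrm{SO}(2n+1,\C))$ be the component with $w_2=0$. For every finite $\Gamma\le\Aut(X)\times\C^*$, acting so as to preserve the Hitchin section, Theorem C gives
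$$\Est\big(M(X,\mathrm{Sp}(2n,\C))/\Gamma\big)=\Est\big(M_0(X,\mathrm{SO}(2n+1,\C))/\Gamma\big).$$
Theorem B refines this identity one automorphism at a time. For an automorphism of $X$, it compares sums over all local types and cocycles, although the individual components for the two groups need not have the same dimensions.

\end{document}
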